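\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

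\title{\Large\bf Gradient Descent with Decreasing Gaussian Noise Is an Optimal First-Order Method on Random Nonconvex Landscapes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies gradient descent with Gaussian noise on a strongly convex quadratic perturbed by a Gaussian random field with isotropic increments. The amplitude of the perturbation is arbitrary, which includes the regime with exponentially many local minimizers. We prove that the iteration $x_{t+1}=x_t-\eta\nabla f(x_t+\sqrt{s_t}\,\xi_t)$, with a linearly decreasing variance $s_t$, reaches the value $-(\cE-\eps)d$ in a number of steps independent of the dimension $d$. Here $\cE$ is an explicit constant. We also prove that no algorithm making at most $c(\eps)d$ value and gradient queries reaches $-(\cE+\eps)d$, whatever its computational power. For power-law and logarithmic perturbations of any amplitude, and for any quadratic part, $-\cE d$ is the global minimum to leading order. On these landscapes, noisy gradient descent therefore finds the global minimum value to any fixed relative accuracy in a dimension-free number of steps.

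\bigskip\noindent
{\bf Keywords}: stochastic gradient descent; global optimization; Gaussian smoothing; random fields; oracle complexity

\bigskip\noindent
{\bf MSC subject classification}: 90C26; 65K05; 60G60; 68Q25
\end{abstract}

\section{Introduction}
When gradient descent is applied to a nonconvex problem
\[
\min_{x\in\R^d}f(x),
\]
it may stop at any local minimizer. The usual remedy is to add noise, and there are two explanations of why this helps. In the first, noise acts as a temperature. This gives global convergence under logarithmic cooling \cite{chs}, on a time scale exponential in the height of the barriers.

In the second, noise acts by smoothing \cite{kly}. If $\xi_t\sim\cN(0,I_d)$, then
\begin{equation}\label{eq:iter}
x_{t+1}=x_t-\eta\nabla f(x_t+\sqrt{s_t}\,\xi_t)
\end{equation}
is stochastic gradient descent (SGD) on a Gaussian convolution of $f$. Letting $s_t$ decrease to zero gives the heuristic known as graduated optimization or Gaussian continuation \cite{mf}. Typical analyses assume that the smoothed functions are strongly convex near a path of minimizers \cite{hls}, or conclude only that the output is stationary \cite{iwit}.

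Bao, Chen and Shao \cite{bcs} turned the smoothing explanation into a global convergence theorem for a concrete class. Their nearly convex functions differ from a one-point strongly convex function by a relative error of order at most $d^{-1/2}$, and SGD with adaptive Gaussian noise converges linearly on them. Their experiments also succeed on functions that the theorem does not cover, and they ask for weaker conditions and broader classes. Against an adversary there is little room to improve. For Lipschitz convex functions and constant accuracy, a perturbation of size $d^{-1/2}$ times logarithmic factors already forces superpolynomially many evaluations \cite{rl}; see also \cite{loginov} for recent work on admissible errors.

This leaves the question of what noise achieves when the perturbation is large but not adversarial. Such a perturbation cannot simply be averaged away, since it determines the position and depth of the global minimum. We answer the question for a standard model of a disordered landscape \cite{fyo,fs,bbm},
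\[
f(x)=\tfrac12\ip{x,Ax}+X(x),\qquad
\E(X(x)-X(y))^2=2d\,B\Big(\frac{\norm{x-y}^2}{2d}\Big),
\]
where $X$ is a Gaussian field. Let $G(z)$ be the limit of $\frac1d\tr(A+zI)^{-1}$, and put
\begin{equation}\label{eq:E}
\cE=\frac12\int_0^\infty\min_{z\ge0}\big\{z+|B''(s)|\,G(z)\big\}\,\dif s.
\end{equation}
We prove the following statements, each with probability tending to one as $d\to\infty$.
\begin{itemize}
\item The iteration \eqref{eq:iter}, with linearly decreasing $s_t$, reaches $-(\cE-\eps)d$ in a number of steps independent of $d$ (Theorem~\ref{thm:alg}).
\item No algorithm with $c(\eps)d$ value and gradient queries reaches $-(\cE+\eps)d$ (Theorem~\ref{thm:lower}).
\item If $|B''|^{-1/2}$ is concave, then $\min f=-\cE d+o(d)$ for every $A$ (Theorem~\ref{thm:global}). The condition does not involve the amplitude of $X$, and it holds for power-law and logarithmic correlations.
\end{itemize}

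The closest earlier work concerns spherical spin glasses. Subag \cite{subag} showed that moving along extreme eigenvectors of the Hessian finds near ground states under a concavity condition of the above type. Message passing algorithms attain the same values and allow an external field \cite{ams,sellke-field}. Huang and Sellke proved that these values cannot be improved by algorithms that are Lipschitz in the disorder \cite{hs}, and extended this to products of spheres \cite{hs-multi}. Langevin dynamics attains the threshold in pure spherical models \cite{sellke-langevin}. For isotropic Gaussian fields on $\R^d$, the progress of a fixed number of gradient steps is asymptotically deterministic \cite{bd}.

Our results go beyond this work in two ways. First, the optimal value is attained for every $B$ and $A$ by a general-purpose iteration. It uses no Hessians or correction terms, and it is not given $A$, $B$ or the center of the quadratic. Second, the lower bound needs no stability assumption and holds up to a linear number of queries. To our knowledge, both points are new even when $A$ is a multiple of the identity.

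The mechanism behind the first result is the heat equation. Lowering the variance by $\dif s$ lowers the smoothed objective by half its Laplacian times $\dif s$. We show that SGD spends almost all of its time at approximate local minimizers of the smoothed objective, and that the Laplacian is large at every such point. Thus it does not matter which local minimizer the iterates follow, or how often they switch.

Section~\ref{sec:notation} fixes notation, and Section~\ref{sec:model} describes the model. Section~\ref{sec:main} states the algorithm and the theorems, which are proved in Section~\ref{sec:proofs}. Section~\ref{sec:concl} concludes.

\section{Notation and preliminaries}\label{sec:notation}
We write $\norm\cdot$ for the Euclidean norm and for the operator norm of a matrix or multilinear form, and $\norm\cdot_F$ for the Frobenius norm. The Laplacian is $\Delta$, and $A+z$ means $A+zI$. An event holds with high probability (w.h.p.) if its probability tends to one as $d\to\infty$. Positive constants $C,c$ never depend on $d$ and may change from line to line.

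We use Dudley's bound, Sudakov's minoration, Gaussian concentration and the Gaussian Poincar\'e inequality; see \cite{at,blm}. We also use the Sudakov--Fernique inequality \cite{at}: if two Gaussian processes have the same mean function and the increments of the first have smaller variances, then the first has the smaller expected supremum.

A GOE matrix $W$ is symmetric with independent centered Gaussian entries, of variance $1/d$ above the diagonal and $2/d$ on it. Let $A=A_d$ be uniformly bounded symmetric matrices whose empirical eigenvalue distributions converge to $\rho$. Pastur's theorem \cite{pastur} states that the eigenvalue distribution of $A+JW$ converges in probability to a compactly supported measure $\rho_J$, and that for all large real $u$,
\begin{equation}\label{eq:pastur}
m(u):=\int\frac{\rho_J(\dif\lambda)}{\lambda+u}
\quad\text{satisfies}\quad
m(u)=\int\frac{\rho(\dif\lambda)}{\lambda+u-J^2m(u)}.
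\end{equation}

\section{Randomly perturbed quadratic functions}\label{sec:model}
\begin{definition}\label{def:model}
Fix $L\ge\alpha>0$, a probability measure $\rho$ on $[\alpha,L]$, and a nonzero measure $\nu$ on $(0,\infty)$ with $\int w^k\nu(\dif w)<\infty$ for all $k\ge1$. Put
\[
B(r)=\int(1-e^{-wr})\,\nu(\dif w).
\]
A \emph{randomly perturbed quadratic} is a function $f(x)=\frac12\ip{x,Ax}+X(x)$ on $\R^d$ such that:
\begin{enumerate}
\item[\bf(a)] $A=A_d$ is deterministic and symmetric, $\alpha I\preceq A\preceq LI$, and its empirical eigenvalue distribution converges to $\rho$;
\item[\bf(b)] $X$ is the smooth centered Gaussian field with $X(0)=0$ and
\begin{equation}\label{eq:incr}
\E(X(x)-X(y))^2=2d\,B\big(\norm{x-y}^2/(2d)\big).
\end{equation}
\end{enumerate}
\end{definition}

\begin{remark}
By Schoenberg's theorem, every continuous $B$ for which \eqref{eq:incr} is possible in all dimensions has this integral form, up to a linear term; see \cite{klim}. A linear term only moves the center of the quadratic, and the moment condition makes $X$ smooth. The scaling makes both parts of $f$ vary by order $d$ over a ball of radius $\sqrt d$.
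\end{remark}

Throughout, $f$ is as in Definition~\ref{def:model}. Define
\[
J(s)=\sqrt{-B''(s)},\qquad G_k(z)=\int\frac{\rho(\dif\lambda)}{(\lambda+z)^k},\qquad
\zeta_*(s)=\min_{z\ge0}\{z+J(s)^2G(z)\},
\]
where $G=G_1$. Thus $\cE=\frac12\int_0^\infty\zeta_*(s)\,\dif s$. The functions $B'$, $J$ and $\zeta_*$ are positive and continuous, and they decrease to zero.

\begin{proposition}\label{prop:z}
The following statements hold.
\begin{enumerate}
\item[\bf(a)] The minimizer $z_*(s)$ in the definition of $\zeta_*(s)$ is unique, continuous and nonincreasing, and it vanishes for large $s$. Moreover, $0<\cE\le\min\{\frac12B'(0)G(0),\int_0^\infty J\}$.
\item[\bf(b)] If $1/J$ is concave, then $z_*(s)=h(B'(s))$ for a continuous, nondecreasing, convex function $h$ on $[0,B'(0)]$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf(a)} The function being minimized is strictly convex, with derivative $1-J^2G_2(z)$. Hence $z_*=0$ if $J^2G_2(0)\le1$, and otherwise $G_2(z_*)^{1/2}=1/J$. This gives the properties of $z_*$. The bounds on $\cE$ follow by taking $z=0$ and $z=J(s)$.

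{\bf(b)} Since $B'$ is strictly decreasing, $h$ is well defined. It is continuous and nondecreasing, and it vanishes near zero. Where $z_*>0$, differentiation of $G_2(z_*)^{1/2}=1/J$ gives
\[
h'(B'(s))=-\frac{z_*'(s)}{J(s)^2}=\frac{G_2(z_*(s))^{3/2}}{G_3(z_*(s))}\,\Big(\frac1J\Big)'(s).
\]
The logarithmic derivative of $G_2^{3/2}/G_3$ is $3(G_4/G_3-G_3/G_2)$, which is nonnegative by the Cauchy--Schwarz inequality. Both factors on the right are therefore nonnegative and nonincreasing in $s$. Hence $h'$ is nondecreasing.
\end{proof}

\subsection{Comparison to existing conditions}
Near convexity in \cite{bcs} asks that $f$ be within $\frac\beta2\norm{x-x^*}^2$ of a one-point strongly convex function, with $\beta\le\frac14\sqrt{\alpha^5/(dL^3)}$. Definition~\ref{def:model} has no smallness condition, since $\nu$ can be multiplied by any constant. In exchange, the convex part is quadratic and the perturbation is random, so neither setting contains the other.

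The model changes character at $J(0)^2G_2(0)=1$. Above this value the expected numbers of critical points and local minimizers grow exponentially in $d$; see \cite{fyo,bbm} for stationary fields and \cite{az} for isotropic increments. By Proposition~\ref{prop:z}, this is exactly the regime in which $z_*(0)>0$.

If $A=\alpha I$ and $s_c=\inf\{s\ge0:J(s)\le\alpha\}$, then
\begin{equation}\label{eq:iso}
\cE=\int_0^{s_c}\Big(J(s)-\frac\alpha2\Big)\dif s+\frac{B'(s_c)}{2\alpha}.
\end{equation}
In this case $f$ restricts to a mixed spin glass on each sphere about the origin, and \eqref{eq:iso} is the threshold of \cite{hs} optimized over the radius. Concavity of $1/J$ is then the familiar condition for full replica symmetry breaking \cite{fs,subag}. Proposition~\ref{prop:z}(b) is what allows the same condition to serve for every $A$.

\subsection{Examples}
\begin{example}[Power-law and logarithmic correlations]\label{ex:long}
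For $a,b>0$ and $0<p<1$, let
\[
B(r)=b\big((a+r)^p-a^p\big)\qquad\text{or}\qquad B(r)=b\ln(1+r/a).
\]
Then $\nu$ has density proportional to $w^{-1-p}e^{-aw}$, with $p=0$ in the second case. The first field is a fractional Brownian field smoothed below the scale $\sqrt{ad}$. In both cases $1/J$ is proportional to $(a+s)^{1-p/2}$, which is concave. As $a\to0$, the landscape has oscillations on more and more scales and $J(0)\to\infty$. For the logarithmic field with $A=\alpha I$ and $\sqrt b\ge\alpha a$, formula \eqref{eq:iso} gives $\cE=\sqrt b\,\ln(\sqrt b/(\alpha a))+\alpha a/2$.
\end{example}

\begin{example}[Short-range correlations]\label{ex:short}
Let $B(r)=1-e^{-r}$ and $A=\alpha I$ with $\alpha<1$. Then $\cE\le\int_0^\infty J=2$. The ball of radius $\sqrt{d/\alpha}$ contains $\alpha^{-d/2}$ points at mutual distance at least $\sqrt d$. Sudakov's minoration gives $\E\min f\le d/2-cd\sqrt{\ln(1/\alpha)}$. For small $\alpha$, the global minimum is thus far below $-\cE d$.
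\end{example}

\section{Stochastic gradient descent with decreasing Gaussian noise}\label{sec:main}
We analyze \eqref{eq:iter} with a linear schedule for the variance and the classical step size of order $T^{-1/2}$.

\begin{algorithm}[h]
\caption{SGD with decreasing Gaussian noise}\label{alg:sgd}
\KwIn{An initial point $x_0$, an initial variance $S>0$, a factor $\theta\in(0,1]$, and a number of steps $T$.}
\KwOut{$x_T$.}
$\eta\leftarrow\theta/\sqrt T$, and $s_t\leftarrow S(1-t/T)$ for $0\le t\le T$\;
\For{$t=0,\ldots,T-1$}{
$x_{t+1}\leftarrow x_t-\eta\nabla f(x_t+\sqrt{s_t}\,\xi_t)$ with an independent $\xi_t\sim\cN(0,I_d)$\;
}
\end{algorithm}

Unlike in the method of \cite{bcs}, the noise is withdrawn after the gradient has been evaluated, as in the anticorrelated scheme of \cite{orvieto}. No estimate of the optimal value is needed. The algorithm itself is not new; our contribution is its analysis.

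\begin{theorem}\label{thm:alg}
Let $\eps,R_0>0$. Choose $S$ sufficiently large, then $\theta$ sufficiently small, and then $T$ sufficiently large, all independently of $d$. For any deterministic initial points with $\norm{x_0}\le R_0\sqrt d$, the output of Algorithm~\ref{alg:sgd} satisfies
\[
\lim_{d\to\infty}\PP\big[f(x_T)\le-(\cE-\eps)d\big]=1.
\]
\end{theorem}

A \emph{first-order algorithm} knows $A$ and $B$ and has a random seed independent of $X$. It queries points of $\R^d$, receives the exact values of $f$ and $\nabla f$ there, and outputs a point $\hat x$. Each query, and the output, may be any measurable function of the seed and the earlier answers.

\begin{theorem}\label{thm:lower}
For every $\eps>0$ there is $c>0$ such that, for all large $d$, every first-order algorithm making at most $cd$ queries satisfies
\[
\PP\big[f(\hat x)\le-(\cE+\eps)d\big]\le e^{-cd}.
\]
\end{theorem}

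\begin{theorem}\label{thm:global}
Suppose that $1/J$ is concave. Then $\frac1d\min f\to-\cE$ in probability. Consequently, with the parameters of Theorem~\ref{thm:alg}, w.h.p.
\[
f(x_T)\le\min f+2\eps d.
\]
This applies to all fields in Example~\ref{ex:long}, for every amplitude and every $A$.
\end{theorem}

\begin{remark}
Theorems~\ref{thm:alg} and~\ref{thm:lower} need no concavity. They show that whenever Algorithm~\ref{alg:sgd} misses the global minimum by order $d$ for all large parameters, as in Example~\ref{ex:short}, so does every algorithm with $o(d)$ queries.
\end{remark}

\begin{remark}
Since $\cE>0$ and $f(0)=0$, the error $2\eps d$ is an arbitrarily small fraction of the gap $f(0)-\min f$. The guarantee concerns the function value, not the distance to a global minimizer. We do not quantify the dependence of $T$ on $\eps$.
\end{remark}

\section{Proofs of the main results}\label{sec:proofs}
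We first collect four technical lemmas, proved in Appendix~\ref{app}, and then prove the three theorems.

\subsection{Preliminaries}
For $s\ge0$ and $\xi\sim\cN(0,I_d)$, let
\[
X_s(x)=\E_\xi X(x+\sqrt s\,\xi),\qquad
F_s(x)=\E_\xi f(x+\sqrt s\,\xi)=\tfrac12\ip{x,Ax}+\tfrac s2\tr A+X_s(x).
\]
The variance in \eqref{eq:incr} equals
\begin{equation}\label{eq:spectral}
2d\int(1-\cos\ip{\omega,x-y})\,\mu(\dif\omega),\qquad \mu=\int\cN(0,wI/d)\,\nu(\dif w).
\end{equation}
Smoothing multiplies $\mu$ by $e^{-s\norm\omega^2}$. Hence $X_s-X_s(0)$ is a field of the same kind. Its measure $\nu_s$ is the image of $(1+2sw/d)^{-d/2}\nu(\dif w)$ under $w\mapsto w/(1+2sw/d)$, and
\begin{equation}\label{eq:moments}
\lim_{d\to\infty}\int w^k\nu_s(\dif w)=\int w^ke^{-sw}\nu(\dif w),\qquad k\ge1.
\end{equation}
By \eqref{eq:spectral}, the joint law of $\nabla X_s(x)$ and $\nabla^2X_s(x)$ does not depend on $x$. The Hessian has the law of $J_d(W+d^{-1/2}gI)$, where $W$ is GOE, $g$ is an independent standard normal variable, and $J_d^2=\int w^2\nu_s(\dif w)\to J(s)^2$. In particular,
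\begin{equation}\label{eq:zeta}
\zeta_s(x):=\frac1d\Delta X_s(x)\sim\cN\Big(0,\frac{J_d^2(d+2)}{d^2}\Big).
\end{equation}

\begin{lemma}\label{lem:reg}
Let $M^2=\int(w+w^4)\nu(\dif w)$. There is an absolute constant $C_0$ such that, with probability at least $1-e^{-d}$,
\[
\norm{\nabla^kX(x)}\le C_0M\,d^{1-k/2}\big(1+\norm x/\sqrt d\big)^{1/2}
\qquad\text{for all }x\in\R^d,\ k=1,2,3.
\]
\end{lemma}

On this event, $f\ge0$ outside a ball of radius $C\sqrt d$, and $f$ is $C\sqrt d$-Lipschitz inside it. Averaging over $\xi$ also gives the following bounds for fixed $R,S$. If $\norm x,\norm{x'}\le R\sqrt d$, $s,s'\in[0,S]$ and $k\in\{1,2\}$, then
\begin{equation}\label{eq:cont}
\begin{aligned}
\norm{\nabla^kX_s(x)}&\le Cd^{1-k/2},\\
\norm{\nabla^kX_s(x)-\nabla^kX_{s'}(x')}&\le Cd^{1-k/2}\big(\norm{x-x'}/\sqrt d+|\sqrt s-\sqrt{s'}|\big).
\end{aligned}
\end{equation}

In the next two lemmas $s$ is fixed, and we write $J=J(s)$ and $\zeta_*=\zeta_*(s)$.

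\begin{lemma}\label{lem:spec}
For every $R$, the $1$-Wasserstein distance between $\rho_J$ and the eigenvalue distribution of $\nabla^2F_s(x)-\zeta_s(x)I$ tends to zero in probability, uniformly over $\norm x\le R\sqrt d$.
\end{lemma}

\begin{lemma}\label{lem:sigma}
Let $\zeta_0=-\min\supp\rho_J$. If $\zeta_0<u<\zeta_*$, then
\[
\Sigma(u):=\int\ln(\lambda+u)\,\rho_J(\dif\lambda)-\int\ln\lambda\,\rho(\dif\lambda)-\frac{u^2}{2J^2}\le-\frac{(\zeta_*-u)^2}{2J^2}.
\]
\end{lemma}

The last lemma is the standard recursion for Poisson cascades. Let $0<m_1<\dots<m_n$, and consider the rooted tree with leaves $\beta\in\mathbb N^n$. Label the children of each node of depth $j-1$ by the points of an independent Poisson process with intensity $m_je^{-m_ju}\dif u$. Let $u(\beta)$ be the sum of the labels on the path to $\beta$. Each node, including the root, also carries an independent mark whose law depends only on its depth.

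\begin{lemma}\label{lem:cascade}
Let $\phi_n(\beta)$ be a fixed function of the marks on the path to $\beta$. Define $\phi_{j-1}=m_j^{-1}\ln\E_j e^{m_j\phi_j}$, where $\E_j$ integrates the mark at depth $j$. If these functions are finite and $\phi_0$ is integrable, then
\[
\E\sup_\beta\{u(\beta)+\phi_n(\beta)\}=\E\phi_0+c_m,
\]
where the finite constant $c_m$ depends only on $m_1,\ldots,m_n$.
\end{lemma}

\subsection{Proof of Theorem \ref{thm:alg}}
The key lemma says that every approximate local minimizer of $F_s$ has a large Laplacian. The use of the Hessian spectrum uniformly in $x$ follows Subag \cite{subag}. The counting step is a smoothed Kac--Rice formula; related estimates for approximate critical points appear in \cite{hs-triv}.

\begin{lemma}\label{lem:key}
For all $R,S,\eps>0$ there is $\delta>0$ such that, w.h.p., every $(x,s)$ with $\norm x\le R\sqrt d$ and $0\le s\le S$ satisfies at least one of the following:
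\begin{enumerate}
\item[\rm(i)] $\norm{\nabla F_s(x)}\ge\delta\sqrt d$;
\item[\rm(ii)] at least $\delta d$ eigenvalues of $\nabla^2F_s(x)$ are at most $-\delta$;
\item[\rm(iii)] $\zeta_s(x)\ge\zeta_*(s)-\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:cont}, the statement at one value of $s$ implies the statement with $(\delta/2,2\eps)$ in a neighborhood of $s$ that is independent of $d$. By compactness it suffices to treat a fixed $s$. We work on the events of Lemmas~\ref{lem:reg} and~\ref{lem:spec}. We choose small constants $\kappa$, $\sigma$ and $\delta\le\sigma^2$ in this order. The constants $C$ below do not depend on them.

Suppose that $x$ violates (i)--(iii). Write $H=\nabla^2F_s(x)$, $\zeta=\zeta_s(x)$ and $N=(H^2)^{1/2}+\kappa I$. Note that $|\zeta|\le C$. If $\zeta\le\zeta_0-\kappa$, then Lemma~\ref{lem:spec} puts a fixed positive fraction of the eigenvalues of $H$ below $-\kappa/2$, which gives (ii) for small $\delta$. Hence
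\[
\zeta_0-\kappa<\zeta<\zeta_*-\eps.
\]
It follows that $|\lambda+\zeta|+\kappa\le\lambda+\zeta+3\kappa$ on $\supp\rho_J$. For $\kappa\le\eps/6$, Lemma~\ref{lem:spec} and Lemma~\ref{lem:sigma} at $u=\zeta+3\kappa$ give
\begin{equation}\label{eq:detup}
\frac1d\ln\frac{\det N}{\det A}-\frac{\zeta^2}{2J^2}\le-\frac{\eps^2}{8J^2}+C\kappa+o(1).
\end{equation}

To bound the same quantity from below, let $\varphi_\sigma$ be the density of $\cN(0,\sigma^2I_d)$ and define
\[
Z=\int_{\R^d}\varphi_\sigma\big(Ay+\nabla X_s(y)\big)\exp\Big(\frac{(1-\kappa)d\,\zeta_s(y)^2}{2J^2}\Big)\dif y.
\]
The law of $(\nabla X_s(y),\zeta_s(y))$ is independent of $y$, and $\int\varphi_\sigma(Ay+p)\,\dif y=1/\det A$ for every $p$. By \eqref{eq:zeta}, $\det A\cdot\E Z\to\kappa^{-1/2}$. Markov's inequality gives $Z\le e^{\kappa d}/\det A$ w.h.p., an event that does not depend on $x$.

Now restrict the integral to $y=x+\sigma N^{-1}v$ with $\norm v\le2\sqrt d$. We have $\norm{HN^{-1}}\le1$ and $\norm{y-x}\le2\sigma\sqrt d/\kappa$. For small $\sigma$, \eqref{eq:cont} yields $|\zeta_s(y)-\zeta|\le\kappa$ and
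\[
\norm{\nabla F_s(y)}\le\delta\sqrt d+\sigma\norm v+C(\sigma/\kappa)^2\sqrt d\le\sigma(\norm v+\kappa\sqrt d).
\]
Thus $\varphi_\sigma(\nabla F_s(y))\ge\sigma^{-d}\varphi_1(v)e^{-3\kappa d}$. The ball $\norm v\le2\sqrt d$ has Gaussian measure at least $3/4$, so
\[
Z\ge\frac{3}{4\det N}\exp\Big(\frac{d\zeta^2}{2J^2}-C\kappa d\Big).
\]
The two bounds on $Z$ show that the left side of \eqref{eq:detup} is at least $-C\kappa-o(1)$. This is a contradiction for small $\kappa$.
\end{proof}

The next lemma holds for deterministic objectives. It shows that the noise already present in \eqref{eq:iter} keeps the iterates away from points of type (ii), in the spirit of \cite{dklh}.

\begin{lemma}\label{lem:dyn}
Let $\tilde f(x)=\frac12\ip{x,Ax}+Y(x)$, where $Y\in C^3(\R^d)$ and $\norm{\nabla^kY}\le Kd^{1-k/2}$ everywhere for $0\le k\le3$. Run Algorithm~\ref{alg:sgd} on $\tilde f$ with $\norm{x_0}\le K\sqrt d$ and $\eta\le1/L$. Let $\tilde F_s$ be the smoothing of $\tilde f$, and put $g_t=\nabla\tilde F_{s_t}(x_t)$ and $H_t=\nabla^2\tilde F_{s_t}(x_t)$. The following hold with $C=C(\alpha,L,K,S)$.
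\begin{enumerate}
\item[\bf(a)] For $0\le t_0<T$,
\[
\E\tilde f(x_T)\le\E\tilde F_{s_{t_0}}(x_{t_0})-\frac S{2T}\sum_{t=t_0+1}^T\E\tr H_t+C(\theta^2+T^{-1/2})d.
\]
\item[\bf(b)] $\frac1T\sum_{t<T}\E\norm{g_t}^2\le C\eta d/\theta^2$.
\item[\bf(c)] Fix $\theta,\delta>0$. Let $\pi_t$ be the probability that $\norm{g_t}\ge\delta\sqrt d$ or that at least $\delta d$ eigenvalues of $H_t$ are at most $-\delta$. Then $\frac1T\sum_{t\le T}\pi_t\to0$ as $T\to\infty$, uniformly in $d$, $A$, $Y$ and $x_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\norm{x_{t+1}}\le(1-\eta\alpha)\norm{x_t}+\eta(L\sqrt S\norm{\xi_t}+K\sqrt d)$. Minkowski's inequality gives $\E\norm{x_t}^4\le Cd^2$. The stochastic gradient at step $t$ therefore has second moment at most $Cd$, and its conditional mean is $g_t$. Moreover,
\begin{equation}\label{eq:hess}
\norm{\nabla^2\tilde F_s(x)-\nabla^2\tilde F_{s'}(x')}\le K\big(\norm{x-x'}/\sqrt d+|\sqrt s-\sqrt{s'}|\big).
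\end{equation}
Taylor's formula and the heat equation $\partial_s\tilde F_s=\frac12\Delta\tilde F_s$ give
\begin{align*}
\E\tilde F_{s_t}(x_{t+1})&\le\E\tilde F_{s_t}(x_t)-\eta\E\norm{g_t}^2+C\eta^2d,\\
\tilde F_{s_{t+1}}(x_{t+1})&\le\tilde F_{s_t}(x_{t+1})-\frac S{2T}\tr H_{t+1}+CT^{-3/2}d.
\end{align*}
Summing and using $\eta^2T=\theta^2$ proves (a). Summing from $t=0$ and keeping the gradient terms proves (b), since $\tilde f\ge-Kd$, $\tilde F_S(x_0)\le Cd$ and $|\tr H_t|\le Cd$.

For (c), part (b) controls the events $\norm{g_t}\ge\delta\sqrt d$. Let $\mathcal B_t$ be the event on the eigenvalues. Fix $\tau\ge1$ and $\eps\in(0,1)$, and let $n=\lceil\tau/\eta\rceil$, so that $n/T\to0$. We consider times $t$ with $t+n\le(1-\eps)T$ and put $e_t=\max_{t\le l\le t+n}\norm{H_l-H_t}$. Doob's inequality gives
\[
\E\max_{t\le l\le t+n}\norm{x_l-x_t}^2\le2\eta^2n\sum_{l=t}^{t+n-1}\E\norm{g_l}^2+C\eta^2nd.
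\]
With (b) and \eqref{eq:hess}, this shows that $\frac1T\sum_t\E e_t\to0$, uniformly in the data.

Let $\E_t$ denote expectation given $\xi_0,\ldots,\xi_{t-1}$. Fix $i$ with $t\le i<t+n$, and let $D_l=\partial x_l/\partial\xi_i$. With $\hat H_l=\nabla^2\tilde f(x_l+\sqrt{s_l}\,\xi_l)$, we have
\[
D_{i+1}=-\eta\sqrt{s_i}\,\hat H_i,\qquad D_{l+1}=(I-\eta\hat H_l)D_l\quad(l>i),\qquad \E_l\hat H_l=H_l.
\]
Hence $\norm{D_l}\le C_\tau\eta$ for $l\le t+n$, and for $l>i$,
\[
\E_tD_{l+1}=(I-\eta H_t)\E_tD_l-\eta\E_t[(H_l-H_t)D_l].
\]
Iterating, and using $\partial g_{t+n}/\partial\xi_i=H_{t+n}D_{t+n}$, we obtain
\[
\Big\lVert\E_t\frac{\partial g_{t+n}}{\partial\xi_i}+\eta\sqrt{s_i}\,H_t^2(I-\eta H_t)^{t+n-i-1}\Big\rVert\le C_\tau\eta\,\E_te_t.
\]
On $\mathcal B_t$, the second matrix has squared Frobenius norm at least $\eta^2\eps S\delta^5d$. Bessel's inequality for the coordinates of $\xi_t,\ldots,\xi_{t+n-1}$, together with Gaussian integration by parts, gives
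\[
\E_t\norm{g_{t+n}}^2\ge\sum_{i=t}^{t+n-1}\Big\lVert\E_t\frac{\partial g_{t+n}}{\partial\xi_i}\Big\rVert_F^2
\ge\eta d\Big(\tfrac12\tau\eps S\delta^5\,\mathbf 1_{\mathcal B_t}-C_\tau\E_te_t\Big).
\]
Here we used $\norm{P+Q}_F^2\ge\frac12\norm P_F^2-d\norm Q^2$ and $e_t\le2K$. Average over $t$ and compare with (b). Counting the omitted times as well, we get, uniformly in the data,
\[
\limsup_{T\to\infty}\frac1T\sum_{t\le T}\PP[\mathcal B_t]\le\eps+\frac{C}{\tau\eps S\delta^5\theta^2}.
\]
Let $\tau\to\infty$ and then $\eps\to0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:alg}]
Assume $\eps\le\min\{1,\alpha/2\}$. It suffices to prove the bound with $C_1\eps$ in place of $\eps$, where $C_1$ denotes constants depending only on $\alpha$ and $L$. Take $S$ so large that
\begin{equation}\label{eq:S}
\int_{S/2}^\infty\zeta_*(s)\,\dif s\le\eps,\qquad C_0^2\int(w+w^4)e^{-Sw/2}\nu(\dif w)<\eps^2.
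\end{equation}

\emph{Localization.} Choose $R\ge R_0$ with $\alpha R\ge2L\sqrt S+C_0M(1+R+2\sqrt S)^{1/2}$. Suppose that the event of Lemma~\ref{lem:reg} holds, that $\eta\le1/L$, and that $\norm{\xi_t}\le2\sqrt d$ for all $t$. Induction then gives $\norm{x_t}\le R\sqrt d$ for all $t$. The condition on the $\xi_t$ fails with probability at most $Te^{-cd}$.

Let $Y(x)=\chi(\norm x^2/d)X(x)$, where $\chi$ is a fixed smooth function with compact support that equals one on $[0,(R+2\sqrt S+1)^2]$. Then $Y$ satisfies the hypothesis of Lemma~\ref{lem:dyn}, with a deterministic $K$ independent of $d,\theta,T$. The runs on $f$ and $\tilde f$ agree w.h.p. For $\norm x\le R\sqrt d$ and $s\le S$, the difference $\tilde F_s-F_s$ and its first two derivatives are $O(e^{-cd})$. We may therefore analyze the run on $\tilde f$. Since $\E\norm{x_t}^4\le Cd^2$, the event that it leaves the ball contributes $o(d)$ to the expectations below.

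\emph{The starting value.} Apply Lemma~\ref{lem:reg} to the finitely many fields $X_{s_t}-X_{s_t}(0)$ with $t\le T/2$. By \eqref{eq:moments} and \eqref{eq:S}, w.h.p.\ they all satisfy
\[
\norm{\nabla X_{s_t}(x)}\le\eps(\sqrt d+\norm x)\qquad\text{for all }x.
\]
Also $|X_{s_t}(0)|\le\eps d$ w.h.p., because this centered variable has variance $O(d)$. Since $\nabla F_s(x)=Ax+\nabla X_s(x)$, we get $\norm x\le\frac2\alpha(\norm{\nabla F_{s_t}(x)}+\eps\sqrt d)$. Hence
\begin{equation}\label{eq:start}
F_{s_t}(x)\le\tfrac12s_t\tr A+C_1\big(\norm{\nabla F_{s_t}(x)}^2+\eps d\big),\qquad t\le T/2.
\end{equation}

\emph{The final value.} Condition on a field $X$ for which the above events hold, together with the event of Lemma~\ref{lem:key} for $(R,S,\eps/S)$. Let $\delta$ be the constant from that lemma, and define $\pi_t$ with $\delta/2$. Then
\[
\E\tr H_t\ge\tr A+d\big(\zeta_*(s_t)-\eps/S-C\pi_t-o(1)\big).
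\]
By Lemma~\ref{lem:dyn}(b), some $t_0\le T/2$ has $\E\norm{g_{t_0}}^2\le C\eta d/\theta^2$. Insert these bounds and \eqref{eq:start} in Lemma~\ref{lem:dyn}(a). The terms containing $\tr A$ cancel, because $s_{t_0}=S(T-t_0)/T$. Since $\zeta_*$ is nonincreasing, $\frac ST\sum_{t>t_0}\zeta_*(s_t)\ge\int_0^{S/2}\zeta_*\ge2\cE-\eps$. Therefore
\[
\frac1d\E\tilde f(x_T)\le-\cE+C_1\eps+C\Big(\theta^2+T^{-1/2}+\frac\eta{\theta^2}+\frac1T\sum_{t\le T}\pi_t\Big)+o(1).
\]
Choose $\theta$ with $C\theta^2\le\eps$. By Lemma~\ref{lem:dyn}(c), the other terms in the bracket contribute at most $\eps$ for all large $T$.

Finally, $x_T$ is a Lipschitz function of $(\xi_0,\ldots,\xi_{T-1})$ with a constant independent of $d$, and $\E\norm{\nabla\tilde f(x_T)}^2\le Cd$. The Gaussian Poincar\'e inequality gives $\operatorname{Var}\tilde f(x_T)=O(d)$. Chebyshev's inequality completes the proof.
\end{proof}

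\subsection{Proof of Theorem \ref{thm:lower}}
\begin{proof}
Count the output as the last of $k\le d$ queries. Gram--Schmidt gives orthonormal vectors $v_1,\ldots,v_k$ such that the $j$th query lies in $V_j=\operatorname{span}(v_1,\ldots,v_j)$. If a query lies in $V_{j-1}$, choose $v_j$ by any fixed measurable rule. Thus $v_j$ is determined before the $j$th answer.

Let $R$ be such that $f\ge0$ outside the ball of radius $R\sqrt d$ on the event of Lemma~\ref{lem:reg}. We claim that for each \emph{fixed} $a\in\R^k$ with $\norm a\le R\sqrt d$, the point $x=\sum_ja_jv_j$ satisfies
\begin{equation}\label{eq:fixed}
\PP\big[f(x)\le-(\cE+\eps/2)d\big]\le e^{-c'd},
\end{equation}
where $c'>0$ is independent of $k$, $a$ and the algorithm. On the event of Lemma~\ref{lem:reg}, $f$ is $C\sqrt d$-Lipschitz on the ball. A union bound over a net of $(1+C/\eps)^k$ vectors $a$ then proves the theorem when $k/d$ is small. We prove \eqref{eq:fixed} in three steps.

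\emph{Step 1: a martingale decomposition.} Let $\cW$ be an isonormal Gaussian process on the Hilbert space $\cH=L^2(\nu)\otimes\bigoplus_{n\ge0}(\R^d)^{\otimes n}$. For $\norm y^2\le Qd$, define
\[
\Phi_Q(y)=(e^{-wQ/2}-1)+\sum_{n\ge1}e^{-wQ/2}\sqrt{w^n/n!}\ (y/\sqrt d)^{\otimes n}\in\cH.
\]
Summing the exponential series shows that $y\mapsto\sqrt d\,\cW(\Phi_{\norm y^2/d}(y))$ satisfies \eqref{eq:incr} and vanishes at zero. We take this field as $X$.

For a subspace $V$, let $\cH_V$ be the closed span of the tensors $\varphi\otimes u_1\otimes\dots\otimes u_n$ with all but at most one of the $u_i$ in $V$. The answer to a query in $V$ consists of values of $\cW$ on $\cH_V$. A tensor with two factors orthogonal to $V$ is orthogonal to $\cH_V$.

Now fix $Q=\norm a^2/d$ and put $U(y)=\sqrt d\,\cW(\Phi_Q(y))$, so that $U(x)=X(x)$. The field $U-U(0)$ has covariance $d\,\psi(\ip{y,y'}/d)$, where
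\begin{equation}\label{eq:psi}
\psi(q)=B(Q)-B(Q-q).
\end{equation}
Let $p_j=\sum_{i\le j}a_iv_i$, with $p_0=0$. In this proof we write $s_j=\norm{x-p_j}^2/d$ and $s_{-1}=\infty$. These numbers are deterministic and nonincreasing, and $s_k=0$. Let $P_j$ be the projection onto $V_j^\perp$. Put $r_0=U(0)$ and $\gamma_0=\nabla U(0)$, and for $j\ge1$ put
\[
r_j=U(p_j)-U(p_{j-1})-a_j\ip{\nabla U(p_{j-1}),v_j},\qquad
\gamma_j=P_j\big(\nabla U(p_j)-\nabla U(p_{j-1})\big).
\]
We have $\ip{\nabla U(p_{j-1}),v_j}=\sum_{i<j}\ip{\gamma_i,v_j}$ and $\gamma_i\perp V_i$. Telescoping gives
\begin{equation}\label{eq:decomp}
X(x)=\sum_{j=0}^kr_j+\sum_{j=0}^k\ip{\gamma_j,x}.
\end{equation}

Let $\cF_j$ be generated by the seed, the first $j$ answers and $(r_i,\gamma_i)_{i\le j}$, and let $\cF_{-1}$ be generated by the seed. The observations in $\cF_j$ are values of $\cW$ at finitely many adaptively chosen elements of $\cH_{V_j}$. By successive Gaussian conditioning, $\cW$ is still isonormal on $\cH_{V_j}^\perp$ given $\cF_j$.

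For $j\ge1$, every tensor defining $r_j$ has at least two factors $v_j$. Every tensor defining $\ip{\gamma_j,u}$, for $u\perp V_j$, has a factor $u$ and a factor $v_j$. These tensors are all orthogonal to $\cH_{V_{j-1}}$. Computing their norms from \eqref{eq:psi}, we find that given $\cF_{j-1}$,
\[
\gamma_j\sim\cN(0,b_jP_j),\qquad b_j=B'(s_j)-B'(s_{j-1})=\int_{s_j}^{s_{j-1}}J(s)^2\,\dif s.
\]
This also holds for $j=0$, and $\sum_jb_j=B'(0)$. Likewise, each $r_j$ is conditionally centered Gaussian. Its variance is at most $d(B(s_{j-1})-B(s_j))$ for $j\ge1$, and at most $dB(Q)$ for $j=0$. Hence $|\sum_jr_j|\le\eps d/8$ except with probability $e^{-cd}$.

\emph{Step 2: a deterministic inequality.} We use the regret argument for proximal follow-the-regularized-leader \cite{mcmahan}. Let $z_j=z_*(s_j)$ and $z_{-1}=0$, so that $z_j$ is nondecreasing. Define
\[
\Psi_j(y)=\tfrac12\ip{y,Ay}+\sum_{i=0}^j\Big(\ip{\gamma_i,y}+\frac{z_i-z_{i-1}}2\norm{y-p_i}^2\Big).
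\]
Let $y_j$ minimize $\Psi_j-\ip{\gamma_j,\cdot}$. This point is $\cF_{j-1}$-measurable, because $p_j$ is. The function it minimizes dominates $\Psi_{j-1}$ and has Hessian $A+z_j$. Therefore
\[
\min\Psi_j\ge\min\Psi_{j-1}+\ell_j,\qquad \ell_j:=\ip{\gamma_j,y_j}-\tfrac12\ip{\gamma_j,(A+z_j)^{-1}\gamma_j}.
\]
Since $\min\Psi_{-1}=0$, evaluating $\Psi_k$ at $x$ and using \eqref{eq:decomp} gives
\begin{equation}\label{eq:regret}
f(x)\ge\sum_jr_j+\sum_j\ell_j-\frac d2\sum_j(z_j-z_{j-1})s_j.
\end{equation}
For $s\in[s_j,s_{j-1}]$ we have $z_{j-1}\le z_*(s)\le z_j$. Consequently,
\[
\sum_{j=0}^k(z_j-z_{j-1})s_j=\sum_{j=1}^kz_{j-1}(s_{j-1}-s_j)\le\int_0^\infty z_*\,\dif s,\qquad
\sum_{j=0}^kb_jG(z_j)\le\int_0^\infty J^2G(z_*)\,\dif s.
\]
Also $\E[\ell_j\mid\cF_{j-1}]\ge-\frac12b_j\tr(A+z_j)^{-1}$, and $\frac1d\tr(A+z)^{-1}\to G(z)$ uniformly in $z\ge0$. With $\bar\ell_j=\ell_j-\E[\ell_j\mid\cF_{j-1}]$, inequality \eqref{eq:regret} becomes
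\begin{equation}\label{eq:final}
f(x)\ge-\cE d-o(d)+\sum_jr_j+\sum_j\bar\ell_j.
\end{equation}

\emph{Step 3: concentration.} Apply the exponential maximal inequality to $\sum_{i\le j}\ip{\gamma_i,u}$ for each $u$ in a $\frac12$-net of the unit sphere. This gives $\max_j\norm{\sum_{i\le j}\gamma_i}\le C\sqrt d$ except with probability $e^{-d}$. Since
\[
y_j=(A+z_j)^{-1}\Big(\sum_{i\le j}(z_i-z_{i-1})p_i-\sum_{i<j}\gamma_i\Big),
\]
we then have $\norm{y_j}\le C_2\sqrt d$ for all $j$, with a constant $C_2$. The Gaussian and chi-square moment generating functions give
\[
\ln\E[e^{-\lambda\bar\ell_j}\mid\cF_{j-1}]\le C\lambda^2b_j(\norm{y_j}^2+d),\qquad 0\le\lambda\le c.
\]
Stop the sum before the first $j$ with $\norm{y_j}>C_2\sqrt d$, and take $\lambda$ to be a small constant. Chernoff's bound gives $\sum_j\bar\ell_j\ge-\eps d/8$ except with probability $e^{-cd}$. Together with \eqref{eq:final}, this proves \eqref{eq:fixed}.
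\end{proof}

\subsection{Proof of Theorem \ref{thm:global}}
The comparison below is a zero-temperature form of Guerra's bound \cite{guerra}, in the cascade formulation of \cite{ass}. Proposition~\ref{prop:z}(b) supplies parameters for which it matches Theorem~\ref{thm:alg}.

\begin{proof}
Theorem~\ref{thm:alg} gives the upper bound on $\min f$. By Lemma~\ref{lem:reg}, w.h.p.\ $\min f$ is within $\eps d$ of the minimum over a fixed finite number of spheres $\mathbb S_Q=\{\norm x^2=Qd\}$. The minimum on each sphere has fluctuations $O(\sqrt d)$ by Gaussian concentration. Since $X$ and $-X$ have the same law, it suffices to prove, for fixed $Q>0$, that
\[
\limsup_{d\to\infty}\frac{E_Q}{d}\le\cE,\qquad E_Q:=\E\max_{x\in\mathbb S_Q}\big\{X(x)-\tfrac12\ip{x,Ax}\big\}.
\]

The function $\psi$ in \eqref{eq:psi} is convex on $[-Q,Q]$. Put $\vartheta(q)=q\psi'(q)-\psi(q)$, so that $\vartheta'(q)=q\psi''(q)$. Take a partition $0=q_0<\dots<q_n=Q$ and a number $\kappa>0$. With $h$ from Proposition~\ref{prop:z}(b), set
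\[
b_j=\psi'(q_j)=B'(Q-q_j),\qquad z_j=h(b_j)+\kappa b_j^2,\qquad m_j=\frac{z_j-z_{j-1}}{b_j-b_{j-1}}.
\]
Since $h$ is convex and nondecreasing, $0<m_1<\dots<m_n$.

In the tree of Lemma~\ref{lem:cascade}, mark the root with a vector of law $\cN(0,b_0I)$. Mark each node of depth $j\ge1$ with a vector of law $\cN(0,(b_j-b_{j-1})I)$ and a scalar of law $\cN(0,d(\vartheta(q_j)-\vartheta(q_{j-1})))$. All marks and labels are independent of $X$ and of each other. Let $\gamma(\beta)$ and $y(\beta)$ be the sums of the vectors and of the scalars along the path to $\beta$.

Suppose that $\ip{x,x'}=qd$ and that the last common ancestor of $\beta,\beta'$ has depth $j$. The increments of $X(x)+y(\beta)$ and of $\ip{\gamma(\beta),x}$ have variances
\[
2d\big(Q\psi'(Q)-\psi(q)-\vartheta(q_j)\big)\qquad\text{and}\qquad 2d\big(Q\psi'(Q)-q\psi'(q_j)\big).
\]
By convexity of $\psi$, the first is at most the second. Condition on the labels and apply the Sudakov--Fernique inequality with the common mean $u(\beta)-\frac12\ip{x,Ax}$. This gives
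\begin{align*}
E_Q+\E\sup_\beta\{u(\beta)+y(\beta)\}
&\le\E\sup_{\beta,\ x\in\mathbb S_Q}\big\{u(\beta)+\ip{\gamma(\beta),x}-\tfrac12\ip{x,Ax}\big\}\\
&\le\tfrac12z_nQd+\E\sup_\beta\big\{u(\beta)+\tfrac12\ip{\gamma(\beta),(A+z_n)^{-1}\gamma(\beta)}\big\}.
\end{align*}
By Lemma~\ref{lem:cascade}, the expected supremum on the left equals
\[
c_m+\frac d2\sum_jm_j\big(\vartheta(q_j)-\vartheta(q_{j-1})\big)\ge c_m+\frac d2\sum_jq_{j-1}(z_j-z_{j-1}).
\]
For the last expectation on the right, let $\gamma\sim\cN(0,(b_j-b_{j-1})I)$. A Gaussian integral gives
\[
\frac1{m_j}\ln\E\exp\Big(\frac{m_j}2\ip{g+\gamma,(A+z_j)^{-1}(g+\gamma)}\Big)
=\frac12\ip{g,(A+z_{j-1})^{-1}g}+\frac1{2m_j}\ln\frac{\det(A+z_j)}{\det(A+z_{j-1})}.
\]
The last term is at most $\frac12(b_j-b_{j-1})\tr(A+z_{j-1})^{-1}$. Apply Lemma~\ref{lem:cascade} again, cancel $c_m$, and sum by parts to obtain
\[
\limsup_{d\to\infty}\frac{2E_Q}d\le b_0G(z_0)+\sum_{j=1}^n(b_j-b_{j-1})G(z_{j-1})+\sum_{j=1}^nz_j(q_j-q_{j-1}).
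\]
As $\kappa$ and the mesh tend to zero, the right side converges to
\[
B'(Q)G(z_*(Q))+\int_0^Q\zeta_*(s)\,\dif s.
\]
Since $z_*$ is nonincreasing, $B'(Q)G(z_*(Q))=\int_Q^\infty J(s)^2G(z_*(Q))\,\dif s\le\int_Q^\infty\zeta_*(s)\,\dif s$. The limit is therefore at most $2\cE$, which completes the proof.
\end{proof}

\section{Conclusions}\label{sec:concl}
We determined the best value that first-order algorithms with $o(d)$ queries can reach on a randomly perturbed quadratic. SGD with decreasing Gaussian noise reaches it, to any fixed relative accuracy, in a dimension-free number of steps. For power-law and logarithmic perturbations, this value is the global minimum at every amplitude. The proofs use both the quadratic form of the convex part and the Gaussian law of the perturbation. It remains open to treat general convex parts and non-Gaussian perturbations, and to decide whether the number of steps can be polynomial in $1/\eps$.

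\appendix
\section{Proofs of technical lemmas}\label{app}

\subsection{Proof of Lemma \ref{lem:reg}}
For unit vectors $u$, put $Y_k(x,u)=d^{(k-1)/2}\nabla^kX(x)[u,\ldots,u]$. By \eqref{eq:spectral},
\[
\E\,Y_k(x,u)Y_k(x',u')=d^k\int\ip{\omega,u}^k\ip{\omega,u'}^k\cos\ip{\omega,x-x'}\,\mu(\dif\omega).
\]
For $k\le3$, Gaussian moment bounds give, with absolute constants,
\[
\E Y_k(x,u)^2\le CM^2,\qquad \E\big(Y_k(x,u)-Y_k(x',u')\big)^2\le CM^2\big(\norm{u-u'}^2+\norm{x-x'}^2/d\big).
\]
By Dudley's bound, the expected supremum of $|Y_k|$ over $\norm x\le2^j\sqrt d$ and unit $u$ is at most $CM\sqrt{(j+1)d}$. By Gaussian concentration, the supremum satisfies the same bound with a larger constant, except with probability $e^{-3(j+1)d}$. Sum over $j\ge0$ and $k\le3$. The norm of a symmetric form of order at most three is bounded by a constant times its supremum on the diagonal, so the lemma follows. \qed

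\subsection{Proof of Lemma \ref{lem:spec}}
At a fixed $x$, the matrix $H^\circ(x)=\nabla^2F_s(x)-\zeta_s(x)I$ has the law of $A+J_d(W-\frac{\tr W}dI)$. Let $\phi$ be Lipschitz. By Pastur's theorem, $\frac1d\tr\phi(H^\circ(x))\to\int\phi\,\dif\rho_J$ in probability. By the Hoffman--Wielandt inequality, this statistic is $C/d$-Lipschitz in the standardized entries of $W$. Any fixed deviation from its limit therefore has probability at most $e^{-cd^2}$ for large $d$.

The ball has an $\eps\sqrt d$-net with $e^{O(d)}$ points. A union bound and \eqref{eq:cont} make the convergence uniform in $x$. By \eqref{eq:cont}, all the spectra lie w.h.p.\ in a fixed compact interval. On this interval, finitely many test functions determine the Wasserstein distance to any given accuracy. \qed

\subsection{Proof of Lemma \ref{lem:sigma}}
On $(\zeta_0,\infty)$, the function $m$ in \eqref{eq:pastur} is positive, decreasing and analytic. Hence $z(u)=u-J^2m(u)$ satisfies $z'\ge1$. By analytic continuation, $m(u)=G(z(u))$ wherever $z(u)>-\alpha$. If $z(u)\ge0$, it follows that $u=z(u)+J^2G(z(u))\ge\zeta_*$. Thus $z<0$ on the nonempty interval $(\zeta_0,\zeta_*)$, and $z$ has a unique zero $u_0\ge\zeta_*$.

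For $u\ge u_0$ we have
\[
\int\ln(\lambda+u)\,\rho_J(\dif\lambda)=\int\ln(\lambda+z(u))\,\rho(\dif\lambda)+\tfrac12J^2m(u)^2.
\]
Indeed, both sides have derivative $m(u)$, and their difference tends to zero at infinity. Since $u_0=J^2m(u_0)$, this gives $\Sigma(u_0)=0$. Finally, $\Sigma'=-z/J^2$, so $\Sigma'(u_0)=0$ and $\Sigma''\le-1/J^2$. Hence $\Sigma(u)\le-(u_0-u)^2/(2J^2)$, which implies the claim. \qed

\subsection{Proof of Lemma \ref{lem:cascade}}
Let $(u_i)$ be a Poisson process with intensity $me^{-mu}\dif u$, and let $Y_i$ be independent copies of a variable $Y$ with $\E e^{mY}<\infty$. Then
\[
\PP\big[\sup_i(u_i+Y_i)\le v\big]=\exp\big(-e^{-mv}\,\E e^{mY}\big).
\]
Thus the supremum has the law of $m^{-1}\ln\E e^{mY}+\mathfrak g/m$, where $\mathfrak g$ is a standard Gumbel variable.

Apply this identity from the leaves upward. Given the marks on the path to a node of depth $j<n$, the supremum over its subtree, counting only the labels below that node, has the law of $\phi_j+c_j+\mathfrak g/m_{j+1}$. The constant $c_j$ depends only on $m_1,\ldots,m_n$. The induction continues because $\E e^{m_j\mathfrak g/m_{j+1}}=\Gamma(1-m_j/m_{j+1})<\infty$. Taking expectations at the root proves the lemma. \qed

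\end{document}
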